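\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.45cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmnonum}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tZ}{\widetilde{Z}}
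\newcommand{\tW}{\widetilde{W}}
\newcommand{\tN}{\widetilde{\cN}}
\newcommand{\es}{{}^e\sigma}
\newcommand{\sm}{\smallsetminus}

\begin{document}

\title{Irreducible smooth mod-$p$ representations of covering groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tG$ be a finite central extension of a connected reductive group over a nonarchimedean local field of residual characteristic $p$, and let $C$ be any field of characteristic $p$. We classify the irreducible smooth $C$-representations of $\tG$ in terms of cuspidal representations of Levi subgroups, without assuming admissibility. For representations whose commutant is algebraic over $C$, which includes all admissible ones, and all of them if $C$ is uncountable, this is a classification in terms of supercuspidal representations. It extends the theorems of Kozio\l--Peskin for $\widetilde{\mathrm{Sp}}_{2n}$ and of Abe--Henniart--Herzig--Vign\'eras for reductive groups. As a consequence we find the composition factors of parabolically induced representations. The proof uses neither the Satake transform nor a change of weight.
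\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $F$ be a nonarchimedean local field of residual characteristic $p$, and $G$ the group of $F$-points of a connected reductive group. The irreducible admissible mod-$p$ representations of $G$ are classified in terms of supercuspidal ones. This is due to Barthel--Livn\'e \cite{BL} for $\mathrm{GL}_2$, to Herzig \cite{Her} for $\mathrm{GL}_n$, to Abe \cite{Abe} for split groups, and to Abe--Henniart--Herzig--Vign\'eras \cite{AHHV} in general. Henniart--Vign\'eras \cite{HV} extended the result from algebraically closed to arbitrary coefficient fields.

Much less is known for covering groups. After Peskin's work on $\widetilde{\mathrm{SL}}_2(F)$ \cite{Pes}, Kozio\l--Peskin \cite{KP} classified the irreducible admissible genuine $\overline{\mathbb F}_p$-representations of the metaplectic double cover of $\mathrm{Sp}_{2n}(F)$, for $p$ odd. Witthaus \cite{Wit} treated the metaplectic cover of $\mathrm{GL}_2(\mathbb Q_p)$. The proof in \cite{KP} rests on a Satake calculation particular to that cover, and we know of no classification for general covers.

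In general rank, these classifications assume admissibility, a restriction discussed in \cite{Questions}. It is a real one: non-admissible irreducible representations were found by Le \cite{Le19}, and are now known to be plentiful \cite{GLS, Koz}. There are even irreducible representations with no central character \cite{Le25}. Ghate--Le--Sheth \cite{GLS} prove that certain representations induced from non-admissible ones are irreducible, and it is remarked in \cite{Questions} that representations with a Hecke eigenvalue remain accessible to the methods of \cite{AHHV}. To our knowledge, however, there is no classification of all irreducible representations even for $\mathrm{GL}_n(F)$ with $n\geq 3$.

We remove both restrictions.

\subsection{Main results}
Let $1\to A\to \tG\to G\to 1$ be any topological central extension by a finite group $A$, possibly trivial, and let $C$ be any field of characteristic $p$. ``Representation'' will mean ``smooth $C$-representation''. To a triple $(P,\sigma,Q)$ as described below we attach, following \cite{AHHV}, the representation
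$$I(P,\sigma,Q):=\Ind_{\tP(\sigma)^-}^{\tG}\left(\es\otimes\St_{Q^-}^{P(\sigma)^-}\right).$$

\begin{thmnonum}[Theorems \ref{classn} and \ref{classn2}]
The map $(P,\sigma,Q)\mapsto I(P,\sigma,Q)$ induces bijections, on equivalence classes, between:
\begin{enumerate}
\item cuspidal triples and all irreducible representations of $\tG$;
\item supercuspidal triples and irreducible representations of $\tG$ of Schur type;
\item admissible supersingular triples and irreducible admissible representations of $\tG$.
\end{enumerate}
Moreover $\End_{\tG}I(P,\sigma,Q)\cong\End_{\tM}\sigma$, where $M$ is the Levi factor of $P$.
\end{thmnonum}

The terms have the following meanings.

\medskip
\noindent 1.~\textit{Schur type.} An irreducible representation is of \emph{Schur type} if its endomorphism algebra is algebraic over $C$. This holds if it is admissible or absolutely irreducible. It always holds if $C$ is uncountable, since the endomorphism algebra is a division algebra of countable dimension.

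\medskip
\noindent 2.~\textit{Supercuspidal representations.} An irreducible representation of Schur type is \emph{supercuspidal} if it is not a subquotient of the parabolic induction of an irreducible representation of Schur type of a proper Levi subgroup. For admissible representations this agrees with the usual notion, and with supersingularity (Proposition \ref{sssc}).

\medskip
\noindent 3.~\textit{Cuspidal representations.} An irreducible representation is \emph{cuspidal} if two conditions hold (Definition \ref{cuspidal}). First, it is not a quotient of a proper parabolic induction of a representation on which some contracting central element acts locally finitely. Second, no isotropic simple factor of the group acts trivially on it. For representations of Schur type, cuspidal is the same as supercuspidal.

\medskip
\noindent 4.~\textit{Triples.} Here $P=MN$ is a standard parabolic subgroup and $\sigma$ is an irreducible representation of $\tM$, of the kind named. It has an extension $\es$ to a larger parabolic subgroup $\tP(\sigma)^-$ (\S\ref{setup}), and $P\subset Q\subset P(\sigma)$. In (1) we also ask that some central element of $\tM$ contracting $N$ act algebraically on $\sigma$. This is automatic in (2) and (3).

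\medskip
For $\tG=\widetilde{\mathrm{Sp}}_{2n}(F)$, the genuine part of (3) is the main theorem of \cite{KP}. For $A=1$, part (3) is the classification of \cite{AHHV, HV}. We also obtain the following.

\begin{thmnonum}[Corollaries \ref{length} and \ref{BD}]
Let $\tau$ be an irreducible representation of Schur type of a standard Levi subgroup $\widetilde L$. Its parabolic induction to $\tG$ is multiplicity free, of length an explicit power of $2$. Suppose that $G$ is split, that $\tG$ is a Brylinski--Deligne cover with quadratic form $\mathsf Q$, and that $A$ acts on $\tau$ by a character of order $d$. If $d\nmid\mathsf Q(\alpha^\vee)$ for every simple root $\alpha$ outside $L$, then the induction is irreducible.
\end{thmnonum}

Two things are not proved here. We do not decide whether a non-admissible supercuspidal representation must be supersingular. And for representations not of Schur type, which occur only when $C$ is countable, we prove (1) but do not compare cuspidality with a condition on subquotients.

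\subsection{Techniques}
We work with a localized form $\cO$ of Emerton's ordinary parts \cite{Eme}, which behaves well without admissibility. Localizations of this kind appear in Heyer's work \cite{Hey}. The formal properties proved in \S\ref{ord} adapt results of \cite{Eme} and \cite{AHV}.

The change of weight theorem is replaced by Theorem \ref{key}. If a subrepresentation of an induced representation has no ordinary parts, then long pro-$p$ Iwahori--Hecke operators kill its invariant vectors. We take a last surviving vector and follow it along a gallery, applying Nakayama's lemma at each wall. This shows that the vector is fixed by a whole simple factor of $\tG$. The choice of that vector is related to the description of supersingular Hecke modules by affine characters, due to Ollivier \cite{Oll} and Vign\'eras \cite{Vig3}. Our argument uses no quadratic or Bernstein relations, and so needs no information about the cover. The only representation-theoretic results we quote concern generalized Steinberg representations of reductive groups (Proposition \ref{steinberg}).

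\section{Notation and Preliminary Results}

\subsection{Reductive groups}
Fix a uniformizer $\varpi$ of $F$ and a maximal split torus $S$ of $G$, with centralizer $Z$, normalizer $\cN$, Weyl group $W_0$ and cocharacter lattice $\Lambda$. Fix a minimal parabolic subgroup $B=ZU$, and let $\Pi$ be the set of simple roots. We write $U_\beta$ for the root group of a nondivisible root $\beta$; it contains $U_{2\beta}$. For $X\subset\Pi$ we have the standard parabolic subgroup $P_X=M_XN_X$ and its opposite $P_X^-=M_XN_X^-$.

Connectedness and components of subsets of $\Pi$ refer to the Dynkin diagram. For $J\subset\Pi$, let $\partial J$ be the set of roots in $\Pi\sm J$ not orthogonal to $J$. Recall that distinct simple roots have $\langle\beta,\alpha^\vee\rangle\leq0$, and that the inverse Cartan matrix of a connected set has strictly positive entries.

For $\lambda\in\Lambda$, let $M_\lambda$ be its centralizer, and $N_\lambda$ the group generated by the $U_\beta$ with $\langle\beta,\lambda\rangle>0$. For $X\subset Y\subset\Pi$, we say that $\lambda$ has \emph{type} $(X,Y)$ if $\langle\alpha,\lambda\rangle$ is zero for $\alpha\in X$ and positive for $\alpha\in Y\sm X$.

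\subsection{Covering groups and splittings}
The preimage in $\tG$ of a subgroup $H\subset G$ is denoted $\widetilde H$. The $p$-part of $A$ acts trivially on every irreducible representation of $\tG$ or of a Levi subgroup. We divide by it, and assume from now on that $p\nmid|A|$.

If $H$ is a pro-$p$ subgroup of $G$, then $\widetilde H$ is pronilpotent, so it is the product of $A$ and its unique Sylow pro-$p$ subgroup. Thus $H$ lifts uniquely to $\tG$, compatibly with inclusions and conjugation. The same holds for root groups and unipotent radicals, which are increasing unions of pro-$p$ groups. We identify all these groups with their lifts. The Bruhat, Iwasawa and Iwahori decompositions then lift to $\tG$. Each $\tM_Y$ is again a finite central extension of a reductive group, so all our results apply to it.

\subsection{Distinguished elements and subgroups}
For $\lambda\in\Lambda$, let $z_\lambda\in\tZ$ be the $2|A|$-th power of any lift of $\lambda(\varpi)$. Commutators of lifts of commuting elements lie in $A$ and are bimultiplicative. Hence $\lambda\mapsto z_\lambda$ is a homomorphism, and $z_\lambda$ is central in $\tM_\lambda$. Conjugation by $z_\lambda$ contracts $N_\lambda$.

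For $J\subset\Pi$, let $M_J'\subset\tG$ be generated by the $U_{\pm\alpha}$ with $\alpha\in J$. It is normal in $\tM_J=\tZ M_J'$. If $J_1\perp J_2$, then $M'_{J_1}$ and $M'_{J_2}$ commute, by uniqueness of lifts. The image of $M_J'$ in $G$ is the image of a simply connected semisimple group $M_J^{\rm is}$, to which the coroots of $J$ lift \cite[II.4]{AHHV}. So $z_\lambda\in M_J'$ for $\lambda\in\bbZ J^\vee$. We put $Z_\alpha:=\tZ\cap M'_\alpha$. This group is normal in $\tM_X$ whenever $\alpha\perp X$.

\begin{lemma}\label{gen}
For $D\subset\Pi$, the group $\tZ\cap M_D'$ is generated by the $Z_\alpha$ with $\alpha\in D$.
\end{lemma}

\begin{proof}
Let $Z'$ be the group they generate. Choose $n_\alpha\in M'_\alpha\cap\tN$ lifting $s_\alpha$, so that $M'_\alpha=U_\alpha Z_\alpha\{1,n_\alpha\}U_\alpha$. Let $\cN'$ be generated by $Z'$ and the $n_\alpha$ for $\alpha\in D$. We have $n_\alpha^2\in Z_\alpha$ and $[n_\alpha,\tZ]\subset Z_\alpha$, so $Z'$ is normal in $\cN'$. Suppose $s_\alpha s_\beta$ has order $m\geq 2$, and let $x=\cdots n_\beta n_\alpha$ have $m-1$ factors. Then $x$ sends $\beta$ to some $\gamma\in\{\alpha,\beta\}$, so $xn_\beta x^{-1}\in Z_\gamma n_\gamma$. Thus the $n_\alpha$ satisfy the Coxeter relations modulo $Z'$, and $\cN'\cap\tZ=Z'$.

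Put $U_D=U\cap M_D$. We claim that $U_D\cN'U_D$ is stable under left multiplication by $n_\alpha$. As $n_\alpha U_D\subset U_Dn_\alpha U_\alpha$, it suffices to consider $n_\alpha U_\alpha n$ for $n\in\cN'$. If $n^{-1}\alpha>0$, this set lies in $n_\alpha nU_D$. Otherwise $(n_\alpha n)^{-1}\alpha>0$, and it lies in $M'_\alpha n_\alpha n\subset U_\alpha\cN'U_D$. Hence $M_D'=U_D\cN'U_D$, and the Bruhat decomposition gives $\tZ\cap M_D'=\tZ\cap\cN'=Z'$.
\end{proof}

\subsection{Representations}
A nonzero representation of a pro-$p$ group has nonzero invariants. For $X\subset Y$, let $\Ind_X^Y$ be the exact functor of smooth induction from $\tP_X^-\cap\tM_Y$ to $\tM_Y$, with the group acting by right translation. Here and below we omit the superscript when $Y=\Pi$.

Let $\sigma$ be a representation of $\tM_X$. For $x\in\sigma$ and a compact open subgroup $H\subset N_X$, let $[H,x]\in\Ind_X\sigma$ be the function supported on $\tP_X^-H$ and equal to $x$ on $H$. These functions generate $\Ind_X\sigma$. For $m\in\tM_X$ and $H\subset H'$ we have
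$$m[H,x]=[mHm^{-1},mx],\qquad \textstyle\sum_{n\in H'/H}n[H,x]=[H',x].$$

We call $\sigma$ \emph{$Y$-finite} if $z_\lambda$ acts locally finitely on it for some $\lambda$ of type $(X,Y)$. As $z_\lambda$ is central in $\tM_X$, the $z_\lambda$-finite vectors of any representation of $\tM_X$ form a subrepresentation. Admissible representations, and irreducible representations of Schur type, are $z_\lambda$-finite for every such $\lambda$.

For $Y\subset K\subset\Pi$, the \emph{generalized Steinberg representation} of $\tM_K$ is
$$\St_Y^K:=\Ind_Y^K1\Big/\sum_{Y\subsetneq Y'\subset K}\Ind_{Y'}^K1.$$
It factors through $M_K$. Suppose $K=K_1\sqcup K_2$ with $K_1\perp K_2$ and $K_1\subset Y$. Then $M'_{K_2}$ is transitive on $(\tP_Y^-\cap\tM_K)\backslash\tM_K$, and therefore
\begin{equation}\label{trivial}
\text{every element of $\tM_Y$ centralizing $M'_{K_2}$ acts trivially on $\St_Y^K$.}
\end{equation}

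\subsection{Localized ordinary parts}\label{ord}
Let $N$ be the unipotent radical of a parabolic subgroup with Levi factor $M$, and $\pi$ a representation of $\tM N$. Set
$$\cO_N\pi:=\varinjlim_H\pi^H,$$
where $H$ runs over the compact open subgroups of $N$, and the transition maps are the traces $\tr_H^{H'}=\sum_{n\in H'/H}n$. This is a smooth representation of $\tM$, and $\cO_N$ is left exact. If $N\neq1$ acts trivially on $\pi$, then $\cO_N\pi=0$.

For $X\subset Y$ we write $\cO_X^Y$ for $\cO_{N_X\cap M_Y}$, a functor from representations of $\tM_Y$ to representations of $\tM_X$. We have $\cO_X=\cO_X^Y\cO_Y$. Indeed, invariants under a compact group commute with filtered colimits, and the groups $H_1H_2$, with $H_2\subset N_X\cap M_Y$ normalizing $H_1\subset N_Y$, are cofinal in $N_X$.

Now let $N=N_\lambda$ and $z=z_\lambda$. Call $H$ \emph{stable} if $zHz^{-1}\subset H$. In that case $\sU:=\tr_{zHz^{-1}}^H\circ z$ acts on $\pi^H$. Since the groups $z^{-k}Hz^k$ are cofinal,
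\begin{equation}\label{loc}
\cO_N\pi=\pi^H[\sU^{-1}],\qquad\text{with $z$ acting as $\sU$.}
\end{equation}

\begin{propn}\label{geom}
Let $K,R\subset\Pi$ and let $\tau$ be a representation of $\tM_K$. There is a natural injection
$$\cO_R\Ind_K\tau\hookrightarrow\Ind_{R\cap K}^R\cO_{R\cap K}^K\tau .$$
For $R=K$ it is an isomorphism $\cO_K\Ind_K\tau\cong\tau$, sending the class of $[H,x]$ to $x$.
\end{propn}

\begin{proof}
The orbits of $P_R$ on $P_K^-\backslash G$ give a finite filtration of $\Ind_K\tau$. Its graded pieces $\pi_w$ consist of functions on $\tP_K^-w\tP_R$ with compact support modulo $\tP_K^-$. Here $w$ runs over lifts of the double coset representatives of minimal length in $W_0$. The open orbit gives the subspace $\pi_1$.

We first show that $\cO_R\pi_w=0$ for $w\neq1$. Choose $\alpha\in\Pi$ with $w\alpha<0$. By minimality, $\alpha\notin R$ and $w\alpha$ is not a root of $M_K$. So $V:=N_R\cap w^{-1}N_K^-w$ contains $U_\alpha$, and is not compact. It is normalized by $\tP_R\cap w^{-1}\tP_K^-w$. Let $f\in\pi_w^H$ be supported in $\tP_K^-w\Omega$, with $\Omega\subset\tP_R$ compact. Choose $u\in V$ with $\omega^{-1}u\omega\notin H$ for all $\omega\in\Omega$, and then $H'\supset H$ containing all the $\omega^{-1}u\omega$. For $r\in\tP_R$,
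$$(\tr_H^{H'}f)(wr)=\sum_{h\in H'/H}f(wrh).$$
The summand is constant on the orbits of the pro-$p$ group $H'\cap r^{-1}Vr$, acting on $H'/H$ from the left. If $f(wrh)\neq0$, then $(rh)^{-1}V(rh)=\omega^{-1}V\omega$ for some $\omega\in\Omega$. This group meets $H'\sm H$, so $hH$ is not a fixed point. The sum therefore vanishes. By left exactness, $\cO_R\Ind_K\tau=\cO_R\pi_1$.

Put $N':=N_R\cap P_K^-=N_R\cap M_K$. Every class in $\cO_R\pi_1$ is represented by some $f\in\pi_1^H$ such that $f|_{N_R}$ is supported in $N'H$. For $H'\supset H$, the function $\tr_H^{H'}f$ has the same property with respect to $H'$, and its value at $1$ is $\tr_{H\cap N'}^{H'\cap N'}f(1)$. So sending $f$ to the class of $f(1)\in\tau^{H\cap N'}$ defines a map $\theta:\cO_R\pi_1\to\cO^K_{R\cap K}\tau$. It is equivariant for $\tM_R\cap\tP_K^-$, whose unipotent radical centralizes $N'$ and acts trivially on the target. Frobenius reciprocity gives the map of the statement.

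Suppose the class of $f$ is in its kernel. Choose a compact subgroup $K_0$ with $\tM_R=(\tM_R\cap\tP_K^-)K_0$. The set $K_0f$ is finite, and $\theta$ kills the class of each of its elements. So for $H'$ large and normalized by $K_0$, each $k\tr_H^{H'}f$ with $k\in K_0$ vanishes at $1$ and has restriction to $N_R$ supported in $N'H'$. It therefore vanishes on $N_R$. As $\tP_K^-\tP_R=\tP_K^-N_RK_0$, we get $\tr_H^{H'}f=0$. The last assertion is clear from the definition of $\theta$.
\end{proof}

\begin{propn}\label{adj}
Let $\sigma$ be a $\Pi$-finite representation of $\tM_X$ and $\pi$ any representation of $\tG$. Then $\cO_X$ induces a bijection
$$\Hom_{\tG}(\Ind_X\sigma,\pi)\xrightarrow{\ \sim\ }\Hom_{\tM_X}(\sigma,\cO_X\pi).$$
\end{propn}

\begin{proof}
Let $z=z_\lambda$, of type $(X,\Pi)$, be locally finite on $\sigma$, and let $H\subset N_X$ be stable. Call an $H$-invariant vector \emph{ordinary} if it is killed by a polynomial in $\sU$ with nonzero constant term. By \eqref{loc}, each $z$-finite vector of $\cO_X\pi$ has a unique ordinary lift to $\pi^H$. Given $\phi:\sigma\to\cO_X\pi$, let $\phi_H(x)$ be this lift of $\phi(x)$. The vector $[H,x]$ is ordinary, so a $\tG$-map inducing $\phi$ must send it to $\phi_H(x)$. This proves injectivity.

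Traces between stable subgroups commute with $\sU$, and so does the action of $\tM_X$. By uniqueness, $\tr_H^{H'}\phi_H(x)=\phi_{H'}(x)$ and $m\phi_H(x)=\phi_{mHm^{-1}}(mx)$. Hence $n[H,x]\mapsto n\phi_H(x)$ defines a $\tP_X$-map $\Psi$ to $\pi$ from the space $E$ of functions supported in the big cell $\tP_X^-N_X$. We claim that
\begin{equation}\label{glue}
\Psi(gf)=g\Psi(f)\quad\text{whenever $g\in\tG$, $f\in E$ and $gf\in E$.}
\end{equation}
Put $H_k=z^kHz^{-k}$. For large $k$ we may write $f=\sum_in_i^{-1}[H_k,x_i]$, where the $n_i$ lie in the support of $f|_{N_X}$ and $x_i=f(n_i)$. Since $gf\in E$, we have $gn_i^{-1}=p_i\bar n_i$ with $p_i\in\tP_X$ and $\bar n_i\in N_X^-$. The $\bar n_i$ lie in a compact set, and the $x_i$ in a finite set, both independent of $k$. Now
$$[H_k,x_i]=z^k[H,z^{-k}x_i],\qquad\phi_{H_k}(x_i)=z^k\phi_H(z^{-k}x_i).$$
The $z^{-k}x_i$ stay in a fixed finite-dimensional space, while $z^{-k}\bar n_iz^k\to1$ uniformly. So for large $k$, each $\bar n_i$ fixes both $[H_k,x_i]$ and $\phi_{H_k}(x_i)$. Then $\Psi(gf)=\sum_ip_i\phi_{H_k}(x_i)=g\Psi(f)$, which is \eqref{glue}.

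Any element of $\Ind_X\sigma$ can be cut, along a finite open partition of the flag variety, into pieces $g_jf_j$ with $f_j\in E$. Send it to $\sum_jg_j\Psi(f_j)$. By \eqref{glue} and passage to a common refinement, this is independent of all choices. It defines the required $\tG$-map.
\end{proof}

Fix an alcove $\cC$ in the apartment of $S$ in the reduced building, and let $\cI$ be its pro-$p$ Iwahori subgroup. The group $\cI$, and a basis of open normal subgroups of it, have Iwahori decompositions with respect to every $(N_{-\lambda},M_\lambda,N_\lambda)$. Their intersections with $N_\lambda$ are stable.

\begin{lemma}\label{adm}
If $\pi$ is admissible and $\lambda$ has type $(X,\Pi)$, then $z_\lambda$ is locally finite on $\cO_X\pi$.
\end{lemma}

\begin{proof}
Take $H=\cI\cap N_X$. A vector of $\pi^H$ is fixed by $K_0=H\cI'$ for one of the normal subgroups $\cI'$ just mentioned. By the Iwahori decomposition, $\sU$ acts on $\pi^{K_0}$ as the Hecke operator of $K_0z_\lambda K_0$. So it preserves this finite-dimensional space. Now apply \eqref{loc}.
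\end{proof}

\begin{propn}\label{steinberg}
Let $Y,R\subset K\subset\Pi$.
\begin{enumerate}
\item The representation $\St_Y^K$ is admissible and absolutely irreducible, and remains so as a representation of $M_K^{\rm is}$.
\item The composition factors of $\Ind_Y^K1$ are the $\St_{Y'}^K$ with $Y\subset Y'\subset K$, each occurring once.
\item We have $\cO_R^K\St_Y^K\cong\St_Y^R$ if $Y\subset R$, and $\cO_R^K\St_Y^K=0$ otherwise.
\end{enumerate}
\end{propn}

\begin{proof}
These are statements about the reductive group $M_K$. Parts (1) and (2) are due to Grosse-Kl\"onne and Herzig for split groups, and to Ly \cite[Th\'eor\`eme 3.1 and \S9]{Ly} in general. Note that $\St_Y^K$ pulls back to a generalized Steinberg representation of $M_K^{\rm is}$; see \cite[\S3.2]{AHV}.

The formula in (3) is proved in \cite[Theorem 1.1(ii) and Corollary 6.5]{AHV} for the right adjoint of $\Ind_R^K$; see also \cite[\S I]{HV} for arbitrary $C$. In particular the value of that adjoint on $\St_Y^K$ is admissible. Fix $\lambda$ of type $(R,K)$. By Proposition \ref{adj} and Lemma \ref{adm}, this value and $\cO_R^K\St_Y^K$ represent the same functor on $z_\lambda$-finite representations. Hence they are isomorphic.
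\end{proof}

\section{Subrepresentations without ordinary parts}

\subsection{Statement}
The following theorem is the main step in the classification. It requires no finiteness assumption.

\begin{thm}\label{key}
Let $\tau$ be a representation of $\tM_K$, and suppose that $\Ind_K\tau$ has a nonzero subrepresentation $\pi$ with $\cO_K\pi=0$. Then there is a connected set $J\subset\Pi$, not contained in $K$, such that $\cO^K_{K\sm\partial J}\tau$ contains a nonzero vector fixed by $M_J'\cap\tM_K$.
\end{thm}

\subsection{Hecke operators}
We recall some facts from Bruhat--Tits theory; see \cite[\S3]{Vig1}. Let $Z^0$ be the parahoric subgroup of $Z$. The group $\tN$ acts on the apartment, and $z_\lambda^{-1}$ translates by a positive multiple of the image of $\lambda$. We have $\tG=\tP_K^-\tN\cI$. The fixer of $\cC$ in $U_\beta$ is $\cI\cap U_\beta$.

For $w\in\tN$, let $\ell(w)$ be the number of walls separating $\cC$ from $w\cC$. We lift each simple affine reflection $s$ to $\tN$, and keep the same letter for the lift. If $J$ is a union of components of $\Pi$, let $S_J$ be the set of those $s$ belonging to $J$, and $\tW_J$ the group generated by $\tZ^0$ and $S_J$. The preimage of the parahoric subgroup attached to $s$ is
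$$\cK_s=\tZ^0\cI\sqcup\cI s\tZ^0\cI .$$
The group $\cI_s:=\cI\cap s\cI s^{-1}$ is normal in $\cK_s$, and is a proper subgroup of $\cI$. We have $\cI=U_s\cI_s$, where $U_s$ is the intersection of $\cI$ with a root group. The fixed points of $U_s$ in the apartment form the half-apartment which contains $\cC$ and is bounded by the wall of $s$.

For a representation $\pi$ of $\tG$, let $T_w$ act on $\pi^{\cI}$ by $T_wv=\sum_{g\in\cI w\cI/\cI}gv$. The number $q_w$ of terms is the same as for $G$. If $\ell(xy)=\ell(x)+\ell(y)$, then $q_{xy}=q_xq_y$. Since $\cI xy\cI\subset\cI x\cI y\cI$, counting cosets gives
\begin{equation}\label{braid}
T_{xy}=T_xT_y\quad\text{if }\ell(xy)=\ell(x)+\ell(y).
\end{equation}
The Iwahori decomposition shows that $T_{z_{k\lambda}}=\sU^k$ on $\pi^\cI$, where $\sU$ is formed with $H=\cI\cap N_\lambda$. So by \eqref{loc},
\begin{equation}\label{nil}
v\in\pi^\cI\text{ has zero image in }\cO_{N_\lambda}\pi\iff T_{z_{k\lambda}}v=0\text{ for large }k.
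\end{equation}

\begin{lemma}\label{long}
Let $J$ be a union of components of $\Pi$, and suppose $\cO_{\Pi\sm\{\beta\}}\pi=0$ for all $\beta\in J$. Then each $v\in\pi^\cI$ is killed by $T_w$ for all $w\in\tW_J$ of sufficiently large length.
\end{lemma}

\begin{proof}
Suppose $T_{w_n}v\neq0$ with $w_n\in\tW_J$ and $\ell(w_n)\to\infty$. Fix $x_0\in\cC$. The vectors $y_n=w_n^{-1}x_0-x_0$ are unbounded and lie in the span of $J^\vee$. After passing to a subsequence, there are $u\in W_0$ and $\beta\in J$ such that every $u^{-1}y_n$ is dominant and $\langle u\beta,y_n\rangle\to\infty$. Choose $\lambda$ with $u^{-1}\lambda$ of type $(\Pi\sm\{\beta\},\Pi)$. Then $N_\lambda$ is conjugate to $N_{\Pi\sm\{\beta\}}$, so $\cO_{N_\lambda}\pi=0$. By \eqref{nil}, after replacing $\lambda$ by a multiple, $T_zv=0$ for $z=z_\lambda$.

Each of the finitely many walls separating $\cC$ from $z^{-1}\cC$ has an equation $\langle\gamma,x-x_0\rangle=c$, with $c>0$ and $\gamma$ a root such that $\langle\gamma,\lambda\rangle>0$. For such $\gamma$ we have $\langle\gamma,y_n\rangle\geq\langle u\beta,y_n\rangle$. So for large $n$ all these walls separate $\cC$ from $w_n^{-1}\cC$. This means that $\ell(w_n)=\ell(w_nz^{-1})+\ell(z)$. By \eqref{braid}, $T_{w_n}v=T_{w_nz^{-1}}T_zv=0$, a contradiction.
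\end{proof}

\begin{lemma}\label{gallery}
Let $\pi\subset\Ind_K\tau$, and let $J$ be a component of $\Pi$ not contained in $K$. Suppose some nonzero $v\in\pi^\cI$ is killed by $T_w$ for all $w\in\tW_J$ of sufficiently large length. Then $\pi^{M_J'}\neq0$.
\end{lemma}

\begin{proof}
Choose $w\in\tW_J$ of maximal length with $T_wv\neq0$. The vectors $tT_wv=T_{tw}v$, for $t\in\tZ^0$, span a finite-dimensional representation of $\tZ^0$. Let $\rho$ be an irreducible subrepresentation of it. For each $s\in S_J$, according as $\ell(sw)>\ell(w)$ or $\ell(sw)<\ell(w)$, formula \eqref{braid} gives
\begin{equation}\label{alt}
T_s\rho=0\qquad\text{or}\qquad\rho\subset T_s\pi^\cI.
\end{equation}

Since $\tG=\tP_K^-\tN\cI$, there is $n\in\tN$ such that the map $\epsilon:\pi\to\tau$, $f\mapsto f(n)$, is nonzero on $\rho$. This map is invariant under $n^{-1}N_K^-n$. Choose $\alpha\in J\sm K$ and $\mu$ of type $(\Pi\sm\{\alpha\},\Pi)$, and put $\lambda=-n^{-1}\mu$. Then $\epsilon$ is $N_\lambda$-invariant. Write
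$$z_\lambda=s_1\cdots s_r\omega,\qquad r=\ell(z_\lambda),\quad\ell(\omega)=0,\quad s_i\in S_J.$$
Proper subsets of $S_J$ generate finite groups of affine transformations. So after replacing $\lambda$ by a multiple, every element of $S_J$ occurs among the $s_i$.

We show by induction on $i$ that $\rho$ is stable under $\cK_{s_i}$. Put $g=s_1\cdots s_{i-1}$ and $s=s_i$. By induction $g\rho=\rho$, so $\epsilon\circ g$ is nonzero on $\rho$. The group $gU_sg^{-1}$ lies in a root group $U_\gamma$, and it fixes $\cC$ but not $z_\lambda\cC$. If we had $\langle\gamma,\lambda\rangle\leq0$, then $\cI\cap U_\gamma$ would fix $z_\lambda\cC$. Hence $U_\gamma\subset N_\lambda$, and $\epsilon\circ g$ is $U_s$-invariant.

For $y\in\pi^\cI$ it follows that $\epsilon(gT_sy)=q_s\epsilon(gsy)=0$. This rules out the second case of \eqref{alt}, so $T_s\rho=0$. Let
$$V=\rho+C[\cI]s\rho$$
be the representation of $\cK_s$ generated by $\rho$. For $x\in\rho$, the relation $s^{-1}T_sx=0$ reads
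$$x=-\sum_{1\neq u\in\cI/\cI_s}s^{-1}usx.$$
Each $s^{-1}us$ occurring here lies outside $\cI$, hence outside $\tZ^0\cI$, hence in $\cI s\tZ^0\cI$. So $V=C[\cI]s\rho$, and the coinvariants satisfy $\dim V_\cI\leq\dim\rho$.

On the other hand, $\cI_s$ acts trivially on $V$, so the restriction of $\epsilon\circ g$ to $V$ factors through $V_\cI$. The $\tZ^0$-map $\rho\to V_\cI$ is therefore nonzero, hence injective, hence bijective. As $\cI$ acts on $V$ through a finite $p$-group, Nakayama's lemma gives $V=C[\cI]\rho=\rho$. This completes the induction.

Thus $\rho$ is stable under $\tW_J$, and so it is fixed pointwise by $y\cI y^{-1}$ for all $y\in\tW_J$. Every element of $U_{\pm\beta}$ with $\beta\in J$ fixes some alcove $y\cC$, and so lies in one of these groups. Hence $M_J'$ fixes $\rho$ pointwise.
\end{proof}

\subsection{Proof of Theorem \ref{key}}
Choose $Y_0\supset K$ minimal with $\cO_{Y_0}\pi\neq0$. Then $Y_0\neq K$. Fix $\alpha\in Y_0\sm K$, so that $\cO_{Y_0\sm\{\alpha\}}\pi=0$. Choose $J$ minimal among the connected subsets of $Y_0$ which contain $\alpha$ and satisfy $\cO_{Y_0\sm\partial J}\pi\neq0$. Such subsets exist: the component of $\alpha$ in $Y_0$ is one. Put $Y=Y_0\sm\partial J$ and $\Sigma=\cO_Y\pi$. Then $J$ is a component of $Y$.

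We claim that $\cO^Y_{Y\sm\{\beta\}}\Sigma=0$ for every $\beta\in J$. For $\beta=\alpha$ this follows from transitivity of $\cO$. For $\beta\neq\alpha$, let $J'$ be the component of $\alpha$ in $J\sm\{\beta\}$. Then $\partial J'\subset\partial J\cup\{\beta\}$, so $Y\sm\{\beta\}\subset Y_0\sm\partial J'$. The claim follows from the minimality of $J$ and transitivity.

We have $Y\cap K=K\sm\partial J$, so Proposition \ref{geom} gives
$$\Sigma\subset\Ind^Y_{K\sm\partial J}\cO^K_{K\sm\partial J}\tau .$$
Lemmas \ref{long} and \ref{gallery}, applied to $\tM_Y$, give a nonzero $f\in\Sigma$ fixed by $M_J'$. Since $M_J'$ is normal in $\tM_Y$, we may translate $f$ so that $f(1)\neq0$. The vector $f(1)$ is fixed by $M_J'\cap\tM_K$. \qed

\section{Classification}

\subsection{Setup}\label{setup}

\begin{defn}\label{cuspidal}
A representation $\sigma$ of $\tM_X$ is \emph{cuspidal} if:
\begin{itemize}
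\item[(C1)] for every $X_1\subsetneq X$, the representation $\cO^X_{X_1}\sigma$ has no nonzero $X$-finite subrepresentation;
\item[(C2)] $\sigma^{M_J'}=0$ for every component $J$ of $X$.
\end{itemize}
\end{defn}

Both conditions pass to subrepresentations. Suppose $\sigma$ is irreducible. Then by Proposition \ref{adj}, (C1) says that $\sigma$ is not a quotient of any $\Ind_{X_1}^X\Sigma$ with $X_1\neq X$ and $\Sigma$ being $X$-finite. Condition (C2) says that no $M_J'$ acts trivially.

For any nonzero representation $\sigma$ of $\tM_X$, set
$$\Pi(\sigma):=\{\alpha\in\Pi:\ \alpha\perp X\text{ and }Z_\alpha\text{ acts trivially on }\sigma\}.$$
Whenever $\sigma$ is given, we write
$$D=\Pi(\sigma),\qquad K=X\sqcup D,\qquad P(\sigma)=P_K.$$
We have $\tM_K=\tM_XM_D'$ and $\tM_X\cap M_D'=\tZ\cap M_D'$. By Lemma \ref{gen}, $\sigma$ extends uniquely to a representation $\es$ of $\tM_K$ trivial on $M_D'$. This extension is smooth, because $M_D'$ contains $N_X\cap M_K$ and $N_X^-\cap M_K$. We also write $\es$ for its restriction to $\tM_Y$, where $X\subset Y\subset K$. For $P=P_X$ and $Q=P_Y$ we define
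\begin{equation}\label{defI}
I(P,\sigma,Q):=\Ind_K\left(\es\otimes\St_Y^K\right)\cong\Ind_Y\es\Big/\sum_{Y\subsetneq Y'\subset K}\Ind_{Y'}\es .
\end{equation}
The isomorphism comes from $\Ind_Y^K\es\cong\es\otimes\Ind_Y^K1$. By Proposition \ref{steinberg}(2), $\Ind_Y\es$ has a finite filtration whose graded pieces are the $I(P,\sigma,P_{Y'})$ with $Y\subset Y'\subset K$, each occurring once.

A \emph{cuspidal triple} is a triple $(P,\sigma,Q)$ as above in which $\sigma$ is irreducible, cuspidal and $\Pi$-finite. Two triples are \emph{equivalent} if they have the same $P$ and $Q$ and isomorphic $\sigma$.

\begin{lemma}\label{transfer}
Let $X\subset Y\subset K$. Then $\sigma$ is $\Pi$-finite if and only if $\es|_{\tM_Y}$ is. If $\es|_{\tM_Y}$ satisfies \textup{(C1)}, then so does $\sigma$.
\end{lemma}

\begin{proof}
Put $D_1=Y\sm X$. For $\nu\in\bbZ D_1^\vee$, the element $z_\nu$ acts trivially on $\es$. If $\mu$ has type $(Y,\Pi)$ and $\nu$ is positive on $D_1$, then $k\mu+\nu$ has type $(X,\Pi)$ for large $k$. Conversely, any $\lambda\in\Lambda$ has a positive multiple of the form $\mu+\nu$, with $\nu\in\bbZ D_1^\vee$ and $\mu\perp D_1$. If $\lambda$ has type $(X,\Pi)$, then $\nu$ is a nonnegative combination of $D_1^\vee$, so $\mu$ has type $(Y,\Pi)$. This proves the first assertion.

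If instead $\lambda$ has type $(X_1,X)$, then $\mu$ has type $(X_1\cup D_1,Y)$. Moreover $\cO^Y_{X_1\cup D_1}\es=\cO^X_{X_1}\sigma$, and $z_\nu$ acts trivially on this space. This proves the second assertion.
\end{proof}

\begin{lemma}\label{tensor}
Let $X\subset Y\subset K$ and $\tau=\es\otimes\St_Y^K$.
\begin{enumerate}
\item The subrepresentations of $\tau$ are the $\es'\otimes\St_Y^K$, for subrepresentations $\sigma'\subset\sigma$.
\item Let $R\subset K$. If $Y\not\subset R\cup X$, then $\cO_R^K\tau=0$. Otherwise
$$\cO^K_R\tau\cong\cO^X_{R\cap X}\sigma\otimes\St_Y^{R\cup X},$$
where $M'_{R\cap D}$ acts trivially on the first factor.
\item The representation $I(P,\sigma,Q)$ is admissible if and only if $\sigma$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{trivial}, $M_X'$ acts trivially on $\St_Y^K$. So by Proposition \ref{steinberg}(1), $\St_Y^K$ is an absolutely irreducible admissible representation of $M_D^{\rm is}$. As $M_D'$ acts trivially on $\es$, we get (1).

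The group $N_R\cap M_K$ is the direct product of $N_{R\cap X}\cap M_X\subset M_X'$ and $N_{R\cup X}\cap M_K\subset M_D'$. The first acts only on $\es$, and the second only on $\St_Y^K$. So (2) follows from Proposition \ref{steinberg}(3).

For (3), parabolic induction preserves admissibility because the flag variety is compact, and reflects it by means of the functions $[H,x]$. By Iwahori decompositions, $\sigma$ is admissible if and only if $\es$ is. If $\tau$ is admissible, so is $\es$, as one sees by tensoring with a nonzero vector. Conversely, suppose $\es$ is admissible, and let $H$ be an open pro-$p$ subgroup of $\tM_K$. The pro-$p$ group $H_D=H\cap AM_D'$ acts on $\es$ through a quotient of $A$, hence trivially. The space $V=(\St_Y^K)^{H_D}$ is finite-dimensional, so it is fixed by an open subgroup $H'\subset H$. Then $\tau^H\subset(\es)^{H'}\otimes V$ is finite-dimensional.
\end{proof}

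\subsection{Main results}
In the next proposition $\sigma$ is allowed to be reducible. This is what later makes admissibility unnecessary.

\begin{propn}\label{sub}
Let $\sigma$ be a nonzero, cuspidal, $\Pi$-finite representation of $\tM_X$. Assume that $\sigma^{Z_\alpha}=0$ for every $\alpha\in\Pi\sm\Pi(\sigma)$ orthogonal to $X$. Then every nonzero subrepresentation of $I(P,\sigma,Q)$ contains $I(P,\sigma',Q)$ for some nonzero $\sigma'\subset\sigma$. In particular, $I(P,\sigma,Q)$ is irreducible for every cuspidal triple.
\end{propn}

\begin{proof}
Let $\tau=\es\otimes\St_Y^K$, and let $\pi\subset\Ind_K\tau$ be nonzero. By Lemma \ref{transfer} and \eqref{trivial}, $\tau$ is $\Pi$-finite. If $\tau':=\cO_K\pi\subset\tau$ is nonzero, Proposition \ref{adj} gives a map $\Ind_K\tau'\to\pi$, and shows that its composite with $\pi\subset\Ind_K\tau$ is the natural inclusion. We then conclude by Lemma \ref{tensor}(1).

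Suppose therefore that $\cO_K\pi=0$. Let $J$ be as in Theorem \ref{key}, fix $\alpha\in J\sm K$, and put $K'=X\cup(D\sm\partial J)$. By Lemma \ref{tensor}(2), we have $Y\subset K'$, and $M_J'\cap\tM_K$ fixes a nonzero vector of
$$\cO^X_{X\sm\partial J}\sigma\otimes\St_Y^{K'}.$$
The subgroup $M'_{J\cap D}$ acts trivially on the first factor, so it has a nonzero fixed vector in the second. It is normal in $\tM_{K'}$, so it acts trivially on $\St_Y^{K'}$. For $\beta\in J\cap D$, it contains $N_{K'\sm\{\beta\}}\cap M_{K'}$. Hence $\cO^{K'}_{K'\sm\{\beta\}}\St_Y^{K'}=0$, and $\beta\in Y$ by Proposition \ref{steinberg}(3).

We may thus apply \eqref{trivial} with $K_1=X\cup(J\cap D)$ and $K_2=D\sm(J\cup\partial J)$. It shows that $\Gamma:=M_J'\cap\tM_X$ acts trivially on $\St_Y^{K'}$. Consequently $\Gamma$ fixes a nonzero vector of $\cO^X_{X\sm\partial J}\sigma$.

Assume first that $X$ meets $\partial J$. Choose $\lambda\in\bbZ J^\vee$ negative on $\alpha$ and zero on $J\sm\{\alpha\}$. Since $J$ is connected, all coefficients of $\lambda$ are strictly negative. So $\lambda$ has type $(X\sm\partial J,X)$. But $z_\lambda\in\Gamma$ fixes a nonzero vector, contradicting (C1).

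Assume now that $X\cap\partial J=\emptyset$. Then $\sigma^\Gamma\neq0$, and $J\cap X$ is a union of components of $X$. By (C2) it is empty, so $J\perp X$. Now $Z_\alpha\subset\Gamma$ and $\alpha\notin\Pi(\sigma)$, contradicting the assumption on $\sigma$.

Finally, that assumption holds for irreducible $\sigma$, since the $Z_\alpha$ in question are normal in $\tM_X$.
\end{proof}

\begin{propn}\label{inj}
Let $(P_X,\sigma,P_Y)$ be a cuspidal triple and $\pi=I(P_X,\sigma,P_Y)$. Then $Y$ is the smallest subset $R\subset\Pi$ for which $\cO_R\pi$ has a nonzero $\Pi$-finite subrepresentation, and $\cO_Y\pi\cong\es$. The triple is determined by $\pi$ up to equivalence, and $\End_{\tG}\pi\cong\End_{\tM_X}\sigma$.
\end{propn}

\begin{proof}
Proposition \ref{geom} and Lemma \ref{tensor}(2) give $\cO_Y\pi\cong\es$, naturally in $\sigma$. This is $\Pi$-finite by Lemma \ref{transfer}.

Conversely, suppose $\cO_R\pi$ has a nonzero $z_\lambda$-finite vector, with $\lambda$ of type $(R,\Pi)$. As $z_\lambda$ is central in $\tM_R$, Proposition \ref{geom} gives such a vector in $\cO^K_{R\cap K}(\es\otimes\St_Y^K)$. So $Y\subset R\cup X$, and this space is $\cO^X_{R\cap X}\sigma\otimes\St_Y^{X\cup(R\cap D)}$. By \eqref{trivial}, $z_\lambda$ acts trivially on the second factor. Since $\lambda$ has type $(R\cap X,X)$, condition (C1) forces $X\subset R$. Hence $Y\subset R$.

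Thus $\pi$ determines $Y$ and $\es|_{\tM_Y}$. By (C2), $X$ is the union of the components $J$ of $Y$ for which $M_J'$ acts nontrivially on $\es$. So $\pi$ determines $X$ and $\sigma$. Finally, the composite of the algebra maps $\End\sigma\to\End\pi\to\End\cO_Y\pi=\End\sigma$ is the identity. The second map is injective, as $\End\pi$ is a division algebra.
\end{proof}

\begin{propn}\label{surj}
Every irreducible representation $\pi$ of $\tG$ is isomorphic to $I(P,\sigma,Q)$ for some cuspidal triple.
\end{propn}

\begin{proof}
Choose $Y$ minimal such that $\cO_Y\pi$ has a nonzero $\Pi$-finite subrepresentation $\Sigma$. The set $Y=\Pi$ qualifies, with $\lambda=0$. Say $z_\lambda$ is locally finite on $\Sigma$, with $\lambda$ of type $(Y,\Pi)$. Then $\Sigma$ satisfies (C1). Indeed, let $Y_1\subsetneq Y$ and let $\mu$ have type $(Y_1,Y)$. A $z_\mu$-finite vector of $\cO^Y_{Y_1}\Sigma\subset\cO_{Y_1}\pi$ is $z_{k\lambda+\mu}$-finite, and $k\lambda+\mu$ has type $(Y_1,\Pi)$ for large $k$. So the vector is zero, by minimality.

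We now shrink $\Sigma$ several times. Given finitely many normal subgroups, we can pass to a nonzero subrepresentation on which each of them acts either trivially or without nonzero fixed vectors. Do this for the groups $M_J'$, where $J$ runs over the components of $Y$. Let $X$ be the union of the components of the second kind, and put $\sigma=\Sigma|_{\tM_X}$. Then $Y\sm X\subset\Pi(\sigma)$ and $\Sigma=\es$, so $\sigma$ and $\Sigma$ have the same subrepresentations. By Lemma \ref{transfer}, $\sigma$ is cuspidal and $\Pi$-finite. Shrink again, using the groups $Z_\alpha$ with $\alpha\perp X$. Then $\sigma$ and all its nonzero subrepresentations satisfy the hypotheses of Proposition \ref{sub}, with the same set $K$.

Proposition \ref{adj} gives a map $\phi:\Ind_Y\es\to\pi$, which is nonzero on $\Ind_Y\es'$ for every nonzero $\sigma'\subset\sigma$. For such $\sigma'$, let $\mathcal Y(\sigma')$ be the set of $Y'$ with $Y\subset Y'\subset K$ such that $\phi$ kills $\Ind_{Y'}\es'$. This set can only grow as $\sigma'$ shrinks, and it never contains $Y$. After shrinking $\sigma$ once more, we may assume that it is independent of $\sigma'$.

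Choose $Y'$ maximal with $Y\subset Y'\subset K$ and $Y'\notin\mathcal Y(\sigma)$, and put $P=P_X$, $Q=P_{Y'}$. By \eqref{defI}, $\phi$ induces a map $I(P,\sigma,Q)\to\pi$, which is nonzero on $I(P,\sigma',Q)$ for every nonzero $\sigma'\subset\sigma$. By Proposition \ref{sub} this map is injective, hence an isomorphism. Since $\sigma'\mapsto\Ind_K(\es'\otimes\St_{Y'}^K)$ is exact and faithful, $\sigma$ is irreducible.
\end{proof}

Together, Propositions \ref{sub}, \ref{inj} and \ref{surj} and Lemma \ref{tensor}(3) give the classification.

\begin{thm}\label{classn}
The map $(P,\sigma,Q)\mapsto I(P,\sigma,Q)$ is a bijection from equivalence classes of cuspidal triples onto isomorphism classes of irreducible representations of $\tG$. The representations $I(P,\sigma,Q)$ and $\sigma$ have isomorphic endomorphism algebras, and one is admissible if and only if the other is. \qed
\end{thm}

\subsection{Corollaries}
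We call an irreducible representation $\pi$ of $\tG$ \emph{supersingular} if no $M_J'$, for $J$ a component of $\Pi$, acts trivially on it, and each $v\in\pi^\cI$ is killed by $T_w$ for all $w\in\tN$ of sufficiently large length.

\begin{propn}\label{sssc}
Let $\pi$ be an irreducible representation of $\tG$.
\begin{enumerate}
\item If $\pi$ is of Schur type, then it is cuspidal if and only if it is supercuspidal.
\item If $\pi$ is supersingular, then it is cuspidal.
\item If $\pi$ is admissible, then the following are equivalent: $\pi$ is supersingular; $\pi$ is supercuspidal; $\pi$ is not a subquotient of the parabolic induction of an irreducible admissible representation of a proper Levi subgroup.
\end{enumerate}
\end{propn}

\begin{proof}
By Theorem \ref{classn}, $\pi$ is cuspidal exactly when its triple $(P_X,\sigma,Q)$ has $X=\Pi$. If $X\neq\Pi$, then $\pi$ is a subquotient of $\Ind_X\sigma$, and $\sigma$ is of Schur type, or admissible, if $\pi$ is.

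Conversely, let $\pi$ be a subquotient of $\Ind_L\tau$, where $L\subsetneq\Pi$ and $\tau$ is irreducible of Schur type. By Theorem \ref{classn} for $\tM_L$, the representation $\tau$ is a subquotient of some $\Ind_{X_1}^L\sigma_1$, with $\sigma_1$ irreducible, cuspidal and of Schur type. In particular $\sigma_1$ is $\Pi$-finite. The composition factors of $\Ind_{X_1}\sigma_1$ are then of the form $I(P_{X_1},\sigma_1,Q_1)$, so $X=X_1\neq\Pi$. This proves (1), and the equivalence of the last two conditions in (3).

For (2), suppose $\cO_R\pi$ has a nonzero $z_\lambda$-finite subrepresentation $\Sigma$, with $\lambda$ of type $(R,\Pi)$ and $R\neq\Pi$. Take a nonzero $x\in\Sigma^{\cI\cap\tM_R}$. The function $[\cI\cap N_R,x]$ is $\cI$-invariant. Its image $v\in\pi^\cI$ under the map of Proposition \ref{adj} has class $x\neq0$ in $\cO_R\pi$. By \eqref{nil}, $T_{z_{k\lambda}}v\neq0$ for arbitrarily large $k$, so $\pi$ is not supersingular.

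Finally, let $\pi$ be admissible and cuspidal. By Lemma \ref{adm}, $\cO_R\pi=0$ for all $R\neq\Pi$. Every element of $\tN$ is an element of length zero times an element of $\tW_\Pi$. So $\pi$ is supersingular, by Lemma \ref{long}.
\end{proof}

Since irreducible representations of Schur type are $\Pi$-finite, we obtain the following.

\begin{thm}\label{classn2}
The bijection of Theorem \ref{classn} matches the triples $(P,\sigma,Q)$ with $\sigma$ supercuspidal with the irreducible representations of Schur type. It matches those with $\sigma$ admissible and supersingular with the irreducible admissible representations. \qed
\end{thm}

\begin{remark}
For admissible representations of $G$ or of $\widetilde{\mathrm{Sp}}_{2n}(F)$, our notion of supersingularity agrees with the one defined by the Satake transform in \cite{AHHV} and \cite{KP}, since each is equivalent to supercuspidality. If $A$ acts on $\sigma$ by a character, it acts on $I(P,\sigma,Q)$ by the same character. So the classification restricts to genuine representations.
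\end{remark}

\begin{cor}\label{length}
Let $L\subset\Pi$, and let $\tau$ be an irreducible representation of $\tM_L$ of Schur type, whose triple in $\tM_L$ is given by $(X,\sigma,Y)$. Then the composition factors of $\Ind_L\tau$ are the $I(P_X,\sigma,P_{Y'})$ with $X\subset Y'\subset X\cup\Pi(\sigma)$ and $Y'\cap L=Y$, each occurring once. In particular $\Ind_L\tau$ has length $2^{|\Pi(\sigma)\sm L|}$.
\end{cor}

\begin{proof}
Write $\tau_Y=\tau$, and define $\tau_{Y_1}$ likewise for $Y\subset Y_1\subset K\cap L$. The representation $\Ind_Y\es=\Ind_L\Ind_Y^L\es$ has two filtrations. One has graded pieces $\Ind_L\tau_{Y_1}$. The other has the irreducible graded pieces $I(P_X,\sigma,P_{Y'})$ with $Y\subset Y'\subset K$. Compare them, using descending induction on $Y$.
\end{proof}

\begin{cor}\label{BD}
Let $\tau$ be as in Corollary \ref{length}. If $A\cap M'_\alpha$ acts nontrivially on $\tau$ for every $\alpha\in\Pi\sm L$, then $\Ind_L\tau$ is irreducible. This applies when $G$ is split, $\tG$ comes from an $n$-fold Brylinski--Deligne cover with quadratic form $\mathsf Q$, and $\mu_n$ acts on $\tau$ by a character whose order divides none of the $\mathsf Q(\alpha^\vee)$ with $\alpha\in\Pi\sm L$.
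\end{cor}

\begin{proof}
If $\alpha\in\Pi(\sigma)$, then $A\cap M'_\alpha\subset Z_\alpha$ acts trivially on $\sigma$, hence on $\tau$. So $\Pi(\sigma)\subset L$, and Corollary \ref{length} applies. In a Brylinski--Deligne cover, the canonical lifts $h_\alpha(x)\in M'_\alpha$ of $\alpha^\vee(x)$ satisfy
$$h_\alpha(x)h_\alpha(y)=(x,y)_n^{\mathsf Q(\alpha^\vee)}h_\alpha(xy),$$
where $(\cdot,\cdot)_n$ is the Hilbert symbol \cite[\S3]{GG}. This symbol is onto $\mu_n$, so $A\cap M'_\alpha$ contains the image of $\mu_n^{\mathsf Q(\alpha^\vee)}$.
\end{proof}

\begin{remark}
For $\widetilde{\mathrm{Sp}}_{2n}(F)$ the long simple root has $\mathsf Q(\alpha^\vee)=1$. We recover the irreducibility of induction from the Siegel Levi subgroup \cite{KP}, now for all genuine irreducible representations of Schur type. For a cover of $\mathrm{GL}_r(F)$ with $\mathsf Q(\alpha^\vee)=\pm1$, every parabolic induction of an irreducible representation of Schur type on which $\mu_n$ acts by a nontrivial character is irreducible. For the double cover of $\mathrm{GL}_2(\mathbb Q_p)$ this is \cite[Proposition 4.20]{Wit}.
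\end{remark}

\end{document}
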